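\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pp}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{Rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}
\title{Non-uniqueness and an $h$-principle for timelike minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

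\begin{abstract}
We study timelike minimal hypersurfaces, or relativistic membranes, in the Minkowski space $\R^{1+3}$. We construct uncountably many $C^1$ solutions which are close to a plane, conserve energy and momentum locally, and have the same past. This gives non-uniqueness of continuous entropy solutions of the Born--Infeld equations as well. We also prove a Nash--Kuiper theorem: a strictly short wave map which satisfies one trace condition is a uniform limit of $C^1$ minimal hypersurfaces. Apart from strictness, these conditions are necessary. The proof is by convex integration. The building blocks are linearly degenerate waves which are switched on and off by the curvature of the hypersurface.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\T=\R/2\pi\Z$, $x=(x^0,x^1,x^2)=(t,y)$ and $\eta=\operatorname{diag}(-1,1,1)$. This paper concerns the Cauchy problem for the timelike minimal surface equation
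\begin{equation}\label{system}
\pa_\alpha\Big(\frac{\eta^{\alpha\beta}\pa_\beta\varphi}{\sqrt{1-(\pa_t\varphi)^2+|\nabla_y\varphi|^2}}\Big)=0,\qquad (\varphi,\pa_t\varphi)|_{t=0}=(\varphi_0,\varphi_1),\qquad y\in\T^2 .
\end{equation}
Smooth solutions also satisfy the conservation laws of energy and momentum,
\begin{equation}\label{conservation}
\pa_\alpha\big(\sqrt{|g|}\,g^{\alpha\beta}\big)=0,\qquad g=\eta+d\varphi\otimes d\varphi,\quad |g|=|\det g|.
\end{equation}
Together, \eqref{system} and \eqref{conservation} say that the graph of $\varphi$ is a critical point of the area under all variations. We take this as the definition of a weak solution. The Minkowski product of $\R^{1+3}$ is denoted by $\ip{\cdot}{\cdot}$.

\begin{df}[Weak solution]\label{def weak}
Let $I$ be an interval, and let $X\in C^1(I\times\R^2;\R^{1+3})$ have a differential which is periodic in $y$. We call $X$ a timelike immersion if $g=g_X=(\ip{\pa_\alpha X}{\pa_\beta X})$ is Lorentzian at every point. We call it stationary if in addition
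\begin{equation}\label{stationary}
\pa_\alpha\big(\sqrt{|g|}\,g^{\alpha\beta}\pa_\beta X\big)=0
\end{equation}
in the sense of distributions. A function $\varphi\in C^1(I\times\T^2)$ is a conservative weak solution of \eqref{system} if $X=(x,\varphi(x))$ is stationary.
\end{df}

\begin{Rmk}
One may test \eqref{stationary} with $C^1$ functions, so the notion is invariant under $C^1$ changes of parameters. For a graph, \eqref{stationary} consists of \eqref{conservation} and the equation in \eqref{system}.
\end{Rmk}

The theory of regular solutions is well developed. Brendle \cite{Bre02} and Lindblad \cite{Lin04} proved global existence for small data. Ai--Ifrim--Tataru \cite{AIT24} used the null condition to lower the regularity needed for local well-posedness, which in two space dimensions they obtain in $H^s\times H^{s-1}$ for $s>2+\frac38$.

Much less is known about weak solutions. Neu \cite{Neu90} observed that a limit of rapidly oscillating solutions need not be a solution. For strings, that is, in one space dimension, the equation becomes linear in suitable parameters. Brenier \cite{Bre05} and Bellettini--Hoppe--Novaga--Orlandi \cite{BHNO10} used this to describe the closure of the set of solutions. Bellettini--Novaga--Orlandi \cite{BNO12} introduced stationary Lorentzian varifolds as weak solutions in any dimension. For membranes there is no linearizing parametrization, and two basic questions arise. \emph{Is a weak solution determined by its past? Which hypersurfaces are limits of weak solutions?} To our knowledge both have remained open. Similar questions arise for the Born--Infeld equations, whose weak limits were studied by Brenier \cite{Bre04}. M\"uller--Palombaro \cite{MP14} solved a related time-independent differential inclusion by convex integration.

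Convex integration goes back to the $C^1$ isometric embeddings of Nash \cite{Nash54} and Kuiper \cite{Kui55}; see also Gromov \cite{Gro86}. De Lellis--Sz\'ekelyhidi \cite{DS13} used it to construct continuous Euler flows. Continuous non-unique flows satisfying the local energy inequality were obtained by De Lellis--Kwon \cite{DK22} in the incompressible case and by Giri--Kwon \cite{GK22} in the compressible case. Non-uniqueness without an entropy condition was proved by Chen--Vasseur--Yu \cite{CVY24} for some one-dimensional systems, and by Qu--Zhang \cite{QZ26} for a semilinear wave equation.

The closest work, and our starting point, is that of Mao--Qu \cite{MQ25} on a linearly degenerate Lam\'e system; see also \cite{MQ25b}. Their building blocks are high-frequency waves of the linearized hyperbolic operator, added one direction at a time. Each consists of a main polarization and a small companion, which can be solved for because the system has two wave speeds. Their solutions are of class $C^{1,\alpha}$ and are not required to satisfy an energy balance. Equation \eqref{system} is linearly degenerate too, but it has a single wave speed, and we must also satisfy the three laws \eqref{conservation}.

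\subsection{Main results}
The first theorem answers the uniqueness question in the negative.

\begin{thm}\label{thm 1}
For all $T,\varepsilon>0$ there are uncountably many conservative weak solutions $\varphi\in C^1([-T,T]\times\T^2)$ of \eqref{system} with $\|\varphi\|_{C^1}\leqslant\varepsilon$ which coincide for $t\leqslant0$. In particular they have the same Cauchy data.
\end{thm}

Adding variables on which $\varphi$ does not depend gives the same statement in every higher space dimension. To describe limits of solutions, we treat the intrinsic metric as a separate unknown, as in the Howe--Tucker form of the membrane action \cite{HT77}.

\begin{df}\label{def sub}
A harmonic pair $(X,G)$ on a compact interval $I$ consists of a smooth timelike immersion $X$ and a smooth Lorentzian metric $G$ on $I\times\T^2$ with $G^{00}<0$ and $\Box_GX=0$. It is a subsolution if
\[
\tr_Gg_X=3\qquad\text{and}\qquad G-g_X\geqslant0\ \text{ as a quadratic form}.
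\]
The subsolution is strict if $G-g_X$ is positive definite everywhere.
\end{df}

\begin{thm}\label{thm 2}
{\rm(a)} Let $(X,G)$ be a strict subsolution on $I$, and let $I'$ be a compact interval in the interior of $I$. Then there are stationary $C^1$ immersions $X_k$ on $I'$ such that
\begin{equation}\label{convergence}
X_k\to X\ \text{ and }\ g_{X_k}\to G\ \text{ uniformly},\qquad \sup_k\|dX_k\|_{C^0}<\infty .
\end{equation}
{\rm(b)} Conversely, let $X$ be a smooth timelike immersion and $G$ a smooth Lorentzian metric with $G^{00}<0$. If \eqref{convergence} holds for some stationary $C^1$ immersions $X_k$, then $(X,G)$ is a subsolution.
\end{thm}

For example, the round cylinder at rest has nonzero mean curvature, and the smooth membrane with its Cauchy data collapses in finite time. Yet on every bounded time interval this cylinder is a uniform limit of stationary $C^1$ immersions (Section \ref{starting}). Theorem \ref{thm 2}(a) has no Riemannian counterpart, since $C^1$ minimal hypersurfaces in Euclidean space are analytic.

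The Born--Infeld equations for fields $\mathbf D,\mathbf B$ on $[-T,T]\times\T^3$ read
\begin{equation}\label{BI}
\pa_t\mathbf B+\curl\pa_{\mathbf D}\mathsf h=0,\qquad \pa_t\mathbf D-\curl\pa_{\mathbf B}\mathsf h=0,\qquad \Div\mathbf D=\Div\mathbf B=0,
\end{equation}
where $\mathbf P=\mathbf D\times\mathbf B$ and $\mathsf h=(1+|\mathbf D|^2+|\mathbf B|^2+|\mathbf P|^2)^{1/2}$. The energy $\mathsf h$ is a strictly convex entropy for small fields. The conservation laws of energy and momentum are
\begin{equation}\label{ABI}
\pa_t\mathsf h+\Div\mathbf P=0,\qquad \pa_t\mathbf P+\Div\frac{\mathbf P\otimes\mathbf P-\mathbf D\otimes\mathbf D-\mathbf B\otimes\mathbf B-\Id}{\mathsf h}=0 .
\end{equation}

\begin{cor}\label{cor BI}
There are uncountably many arbitrarily small continuous weak solutions of \eqref{BI} and \eqref{ABI} which coincide for $t\leqslant 0$.
\end{cor}

\begin{Rmk}
We obtain no H\"older exponent for $d\varphi$, and we do not claim that the common Cauchy data are more regular than $C^1\times C^0$. Subsolutions which are not strict are not covered by Theorem \ref{thm 2}(a).
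\end{Rmk}

We now describe the proof. An immersion is stationary when it is both harmonic and isometric for some metric $G$. We keep the linear equation $\Box_GX=0$ exact at every step, and we increase $g_X$ towards $G$ by Kuiper corrugations whose phases are null for $G$. Three points are new.

First, the amplitude of such a corrugation obeys a transport equation, so it cannot simply be cut off. The tangential part of the transport error is absorbed by a change of $G$ of size $O(\lambda^{-1})$, where $\lambda$ is the frequency. For the normal part we add a companion polarization, as in \cite{MQ25}. Our companion is tangent to the hypersurface and acts on the normal direction through the second fundamental form. The curvature thus takes over the role of the gap between the two wave speeds.

Second, the companion is small only if the curvature is large. We arrange this by first adding a seed wave with small slope and high frequency.

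Third, null corrugations do not change $\tr_Gg_X$ to leading order, so they cannot remove errors in the trace condition. We remove these errors by oscillations of $G$ with a spacelike phase.

The doubling of the approximate solutions that produces non-uniqueness follows \cite{DK22,GK22,MQ25}. The oscillatory expansions are those of geometric optics \cite{Lax57}.

\subsection{Organization of the paper}
Section \ref{outline} states the three propositions that drive the iteration. Section \ref{construction} constructs the starting pairs, the building blocks and the perturbation. Sections \ref{metric error} and \ref{trace error} treat the metric error and the trace error. The main results are proved in Section \ref{main proof}. The appendices contain the linear estimates and two technical lemmas.

\section{Outline of the induction scheme}\label{outline}
We write $\|\cdot\|$ for the supremum norm, and we measure tensors by their components. Put $\tau=\sqrt{|G|}\,G^{-1}$. In three dimensions $\det\tau=-\sqrt{|G|}$ and $G=-(\det\tau)\tau^{-1}$, so we may use $\tau$ as the unknown in place of $G$. The equation $\Box_GX=0$ reads
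\begin{equation}\label{wave}
\pa_\alpha(\tau^{\alpha\beta}\pa_\beta X)=0 .
\end{equation}
The \emph{metric error} and the \emph{trace error} of a harmonic pair are
\begin{equation}\label{errors}
D=G-g,\qquad m=\tau^{\alpha\beta}g_{\alpha\beta}+3\det\tau=-\sqrt{|G|}\,\tr_GD .
\end{equation}
Let $n$ be the positively oriented unit normal of $X$. The invertible $4\times4$ matrix $\cF=(\pa_0X,\pa_1X,\pa_2X,n)$ is the \emph{frame} of $X$.

A form which lies between two Lorentzian forms is Lorentzian, since it is positive on a plane and negative on a line. Differentiating the inverse along the segment that joins them, we obtain for Lorentzian $g$ and $G$
\begin{equation}\label{monotone}
G\geqslant g\iff G^{-1}\leqslant g^{-1},
\end{equation}
and likewise with strict inequalities.

We call a pair of Lorentzian forms $(g,G)$ \emph{admissible} if $G^{00}<0$, $G_{00}<0$, and $H=3G-g$ satisfies $H_{00}<0<H_{22}$. Throughout, $\cK$ is a compact set of admissible pairs.

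For $k\in\R^2\setminus\{0\}$ let $\xi(G,k)=(k_0,k)$ be the $G$-null covector with the larger of the two possible values of $k_0$. The directions $k/|k|$ parametrize the null lines bijectively.

\begin{lm}[Geometric lemma]\label{geometric}
Given $\cK$ and $c\in(0,1)$, there are finitely many $k_j\in\Z^2\setminus\{0\}$ with distinct directions and smooth functions $\rho_j$ such that
\[
E=\sum_j\rho_j(G,E)^2\,\xi(G,k_j)\otimes\xi(G,k_j)
\]
whenever $G$ occurs in $\cK$, $\tr_GE=0$ and $c\Id\leqslant E\leqslant\Id$. The directions can be chosen outside any given finite set.
\end{lm}
\begin{proof}
Let $E$ be positive definite and traceless. In a suitable $G$-orthonormal coframe, with $\omega_0$ timelike,
\[
E=(d_1+d_2)\omega_0^2+d_1\omega_1^2+d_2\omega_2^2=\sum_{a=1,2}\ \sum_\pm\frac{d_a}2(\omega_0\pm\omega_a)^2,\qquad d_a>0 .
\]
So the open set of such $E$ lies in the interior of the convex cone generated by squares of null covectors. Rational directions are dense. Hence $E$ is a combination, with positive coefficients, of finitely many squares $\xi(G,k)^2$ with $k\in\Z^2$ which span the traceless forms. The coefficients extend to smooth positive functions near $(G,E)$. Cover the compact set of pairs $(G,E)$ by finitely many such patches. Perturb the directions slightly so that they are distinct and avoid the given set, and glue with a partition of unity of the form $\sum\phi^2=1$.
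\end{proof}

We shall treat finitely many pairs at once. We say that a finite family \emph{agrees up to time $s$} if all its members coincide for $t\leqslant s$. In the next two propositions, $I^+$ is any compact interval in the interior of $I$.

\begin{pp}[Inductive proposition]\label{inductive}
Given $\cK$ and $c\in(0,1)$, there are $\delta_*,C>0$ with the following property. Let $(X,G)$ be a harmonic pair on $I$ with $(g,G)\in\cK$ everywhere. Let $E$ be a smooth symmetric tensor with
\[
\tr_GE=0,\qquad c\delta\Id\leqslant E\leqslant\delta\Id,\qquad 0<\delta\leqslant\delta_* .
\]
Then for every $\nu>0$ there is a harmonic pair $(X^+,G^+)$ on $I^+$ with
\begin{equation}\label{inductive est}
\|X^+-X\|+\|G^+-G\|+\|g^+-g-E\|\leqslant\nu,\qquad \|\cF^{-1}\cF^+-\Id\|\leqslant C\delta^{1/2}.
\end{equation}
If a finite family of such triples $(X,G,E)$ agrees up to time $s$, the new pairs can be chosen to agree up to time $s-\nu$.
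\end{pp}

\begin{pp}[Trace proposition]\label{trace}
Given $\cK$, there are $e_*,C>0$ with the following property. Let $(X,G)$ be a harmonic pair on $I$ with $(g,G)\in\cK$ everywhere and $\|m\|\leqslant e^2$, where $0<e\leqslant e_*$. Then for every $\nu>0$ there is a harmonic pair $(X^+,G^+)$ on $I^+$ with
\[
\|X^+-X\|_{C^1}\leqslant\nu,\qquad\|G^+-G\|\leqslant Ce,\qquad\|m^+\|\leqslant Ce^4+\nu .
\]
If a finite family of such pairs agrees up to time $s$, the new pairs can be chosen to do so too.
\end{pp}

\begin{pp}[Bifurcating proposition]\label{bifurcating}
Let a finite family of harmonic pairs on $I$ agree up to time $s$. Let $J\subset I\cap(s,\infty)$ be an open interval, and let $\nu>0$. Then each member $(X,G)$ can be replaced by two harmonic pairs $(X^\flat,G)$ and $(X^\sharp,G^\sharp)$ on $I$, so that the doubled family agrees up to time $s$ and
\[
\|X^\flat-X\|_{C^2}+\|X^\sharp-X\|_{C^1}+\|G^\sharp-G\|\leqslant\nu,\qquad \sup_{J\times\T^2}|\ip{n^\sharp}{\pa^2X^\sharp}|\geqslant\nu^{-1}.
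\]
\end{pp}

\section{Construction of the starting pairs and the perturbation}\label{construction}
\subsection{The starting pairs}\label{starting}
For Theorem \ref{thm 1} we start from the plane, with
\begin{equation}\label{plane}
X_0=(t,x^1,x^2,0),\qquad G_0^{-1}=\eta^{-1}-\delta\operatorname{diag}(2,1,1),\qquad 0<\delta\ll1 .
\end{equation}
Then $\Box_{G_0}X_0=0$, $\tr_{G_0}\eta=3$ and $G_0-\eta=\delta\operatorname{diag}(2,1,1)+O(\delta^2)$. So this is a strict subsolution.

For the cylinder $X=(t,\cos x^1,\sin x^1,x^2)$ we have $g=\eta$, and we take
\[
G^{-1}=\begin{pmatrix}-5/2&-1&0\\-1&0&0\\0&0&1/2\end{pmatrix},\qquad G-g=\begin{pmatrix}1&-1&0\\-1&3/2&0\\0&0&1\end{pmatrix}>0 .
\]
Here $\tr_Gg=3$, and $\Box_GX=0$ because $G^{11}=0$. So this is also a strict subsolution.

\subsection{Phases and cutoffs}
A \emph{slab} is a set $S=J\times\T^2$, where $J$ is a compact interval in the interior of $I$. A \emph{phase} on $S$ is a smooth function $u$ such that, for some $k\in\Z^2$,
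\[
\tau(du,du)=0,\qquad u-k\cdot y\ \text{ is periodic},\qquad k\cdot\nabla_yu>0 .
\]
With it we associate the vector field $L$ and the transport operator $\cT$ given by
\[
L^\alpha=\tau^{\alpha\beta}\pa_\beta u,\qquad \cT=2L+\pa_\alpha L^\alpha .
\]
The integral curves of $L$ are the \emph{rays}. Since $L^0\neq0$, every ray crosses the slab. Two phases $u,v$ are \emph{transversal} if $\tau(du,dv)\ne0$ wherever both are defined. This holds exactly when $du$ and $dv$ are nowhere parallel.

A \emph{profile} is a smooth function of $(x,\theta)$ which is periodic in $y$ and in $\theta\in\T$. A prime denotes $\pa_\theta$. The operators $\pa_\alpha$, $L$ and $\cT$ act on profiles at fixed $\theta$. All frequencies are integers, so substituting $\theta=\lambda u$ in a profile gives a periodic function.

\begin{lm}\label{cutoff}
Suppose that every ray meets an open set $\Gamma\subset(t_1,t_2)\times\T^2$. Then there is a smooth $\chi$ on $S$ such that $\chi=1$ for $t\leqslant t_1$, $\chi=0$ for $t\geqslant t_2$, and $L\chi$ has compact support in $\Gamma$.
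\end{lm}
\begin{proof}
Label the rays by $y_0\in\T^2$. Cover $\T^2$ by finitely many open sets $O_a$ such that $J_a\times O_a\Subset\Gamma$, in the coordinates $(t,y_0)$, for some open intervals $J_a$. Put $\chi=\sum\phi_a(y_0)\chi_a(t)$, where $\phi_a$ is a subordinate partition of unity and $\chi_a$ drops from $1$ to $0$ inside $J_a$.
\end{proof}

We say that $X$ is \emph{bent along} a phase if the functions $f,Lf,L^2f,L^3f$, where $f=\ip n{L^2X}$, have no common zero in the slab. Then $f$ does not vanish identically on any segment of a ray. The next two lemmas are proved in Appendix \ref{technical}.

\begin{lm}\label{generic}
Let $(X,G)$ be a harmonic pair and $v$ a phase. There are periodic solutions $\psi$ of \eqref{wave}, arbitrarily small in $C^\infty$, such that $X+\psi$ is bent along $v$.
\end{lm}

\begin{lm}\label{persistence}
Let $u$ be a phase for $\tau$ on each of finitely many disjoint slabs, and let
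\begin{equation}\label{tau lambda}
\tau^\lambda=\tau+\lambda^{-1}\sigma_1(x,\lambda u)+\lambda^{-2}\sigma_2(x,\lambda u),
\end{equation}
where the profiles $\sigma_1,\sigma_2$ are supported in the interior of these slabs. Let $v$ be a phase for $\tau$ on a slab $S'$, transversal to $u$. Suppose that $S'$ contains a time near which $\sigma_1=\sigma_2=0$. Then for large $\lambda$ there is a phase $v^\lambda$ for $\tau^\lambda$ on $S'$. As $\lambda\to\infty$ it converges to $v$ in $C^1$ and stays bounded in $C^2$.
\end{lm}

\subsection{Definition of the building blocks}
\begin{lm}\label{block}
Let $(X,G)$ be a harmonic pair on $I$, and let $u$ be a phase on a slab $S$. Let $A^0$ be an $\R^{1+3}$-valued profile supported in the interior of $S$. Suppose that the range $\Pi(x,\theta)$ of $dX+(A^0)'\otimes du$ is a timelike hyperplane, with unit normal $N(x,\theta)$, and put
\[
\kappa=\ip N{L^2X}.
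\]
Assume that there are an open set $\Gamma$ in the interior of $S$ and a time $t_1$ such that
\begin{itemize}
\item[(i)] $\kappa\neq0$ on $\Gamma\times\T$, and $\cT A^0$ has compact support in $\Gamma\times\T$;
\item[(ii)] $A^0=0$ for $t\geqslant t_1$, and every ray meets $\Gamma\cap\{t>t_1\}$.
\end{itemize}
Define
\begin{equation}\label{companion}
b=-\frac{\ip N{\cT A^0}}{2\kappa},\qquad A=A^0+b\,LX .
\end{equation}
Then for all large $\lambda$ there is a harmonic pair $(X^\lambda,G^\lambda)$ on $I$ which equals $(X,G)$ at all times before $S$. Its tensor $\tau^\lambda$ has the form \eqref{tau lambda} with $\sigma_1,\sigma_2$ supported in $\Gamma\times\T$, and uniformly on $I\times\T^2$
\begin{equation}\label{block est}
\begin{gathered}
X^\lambda=X+O(\lambda^{-1}),\qquad dX^\lambda=dX+A'(x,\lambda u)\otimes du+O(\lambda^{-1}),\\
\pa^2X^\lambda=\lambda A''(x,\lambda u)\,du\otimes du+O(1).
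\end{gathered}
\end{equation}
The same holds for finitely many disjoint slabs treated simultaneously.
\end{lm}
\begin{proof}
Write $\xi=du$ and $P=dX+A'\otimes\xi$. Since $\xi(L)=0$,
\[
P=\big(dX+(A^0)'\otimes\xi\big)\circ(\Id+b'L\otimes\xi),\qquad P(L)=LX .
\]
So $P$ is injective, its range is $\Pi$, and $LX\in\Pi$. For every scalar profile $c$ we have $\cT(c\,LX)=2c\,L^2X+(\cT c)LX$, and therefore
\begin{equation}\label{control}
\ip N{\cT(c\,LX)}=2c\kappa .
\end{equation}

Consider \eqref{tau lambda} together with the ansatz
\[
\tilde X=X+\lambda^{-1}A(x,\lambda u)+\lambda^{-1}Y(x)+\lambda^{-2}A_2(x,\lambda u).
\]
Put $W_i^\alpha=\sigma_i^{\alpha\beta}\xi_\beta$. These vector fields may be prescribed freely: if $\xi(U)=1$, take $\sigma_i=W_i\otimes U+U\otimes W_i-\xi(W_i)U\otimes U$. The flux $\tau^{\lambda,\alpha\beta}\pa_\beta\tilde X$ is a finite sum $\sum_j\lambda^{-j}Q_j^\alpha(x,\lambda u)$, where
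\begin{align*}
Q_0^\alpha&=\tau^{\alpha\beta}\pa_\beta X+L^\alpha A',\\
Q_1^\alpha&=\sigma_1^{\alpha\beta}P_\beta+\tau^{\alpha\beta}\pa_\beta(A+Y)+L^\alpha A_2',\\
\xi_\alpha Q_2^\alpha&=P(W_2)+W_1^\beta\pa_\beta(A+Y)+\xi(W_1)A_2'+LA_2 .
\end{align*}
The coefficient of $\lambda^{-j}$ in its divergence is $\pa_\alpha Q_j^\alpha+\xi_\alpha(Q^\alpha_{j+1})'$. There is no term of order $\lambda$, because $\xi(L)=0$. By \eqref{wave}, the coefficients of $1$ and $\lambda^{-1}$ are
\begin{gather}
\big[P(W_1)+\cT A\big]',\label{order 0}\\
\big[P(W_2)+\cT A_2+\xi(W_1)A_2'+W_1^\beta\pa_\beta(A+Y)\big]'+\Sigma+\pa_\alpha(\tau^{\alpha\beta}\pa_\beta Y),\label{order 1}
\end{gather}
where $\Sigma=\pa_\alpha(\sigma_1^{\alpha\beta}P_\beta+\tau^{\alpha\beta}\pa_\beta A)$.

By \eqref{companion} and \eqref{control}, $\cT A$ takes values in $\Pi$. So $P(W_1)=-\cT A$ defines a profile $W_1$ with compact support in $\Gamma\times\T$, and \eqref{order 0} vanishes.

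Let $\overline\Sigma$ be the mean of $\Sigma$ in $\theta$. Let $Y$ solve $\pa_\alpha(\tau^{\alpha\beta}\pa_\beta Y)=-\overline\Sigma$ with zero data at the left end of $I$. Then \eqref{order 1} vanishes provided that
\begin{equation}\label{second}
P(W_2)+\cT A_2+\xi(W_1)A_2'=r,\qquad r:=-W_1^\beta\pa_\beta(A+Y)-\pa_\theta^{-1}(\Sigma-\overline\Sigma).
\end{equation}
The profile $r$ vanishes near the beginning of $S$ and for $t\geqslant t_1$. Solve $\cT\tilde A=r$ along the rays, with $\tilde A=0$ at the beginning of $S$. By (ii), Lemma \ref{cutoff} applies to $\Gamma\cap\{t>t_1\}$ and gives a cutoff $\chi$. Put $A_2^0=\chi\tilde A$. Then
\[
\tilde r:=\cT A_2^0+\xi(W_1)(A_2^0)'-r=2(L\chi)\tilde A+\xi(W_1)(A_2^0)'
\]
has compact support in $\Gamma\times\T$. Set $A_2=A_2^0-(2\kappa)^{-1}\ip N{\tilde r}LX$. By \eqref{control}, and because $LX\in\Pi$, the profile $\cT A_2+\xi(W_1)A_2'-r$ takes values in $\Pi$. So \eqref{second} determines $W_2$, with compact support in $\Gamma\times\T$.

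The remaining error $f^\lambda=\pa_\alpha(\tau^{\lambda,\alpha\beta}\pa_\beta\tilde X)$ is supported in $S$ and satisfies $|\pa^kf^\lambda|\lesssim\lambda^{k-2}$. Let $\psi$ solve $\pa_\alpha(\tau^{\lambda,\alpha\beta}\pa_\beta\psi)=-f^\lambda$ with zero data at the left end of $I$, and put $X^\lambda=\tilde X+\psi$. Lemma \ref{energy}(a) gives \eqref{block est}. Since $\Pi$ is timelike, $X^\lambda$ is a timelike immersion for large $\lambda$. For several slabs, the same formulas are used on each of them, with one function $Y$ and one function $\psi$.
\end{proof}

\subsection{Definition of the perturbation}\label{perturbation}
Fix a harmonic pair and a slab $S=\{|t-t_*|\leqslant9\ell\}$. The constructions below apply equally to finitely many disjoint slabs.

\subsubsection*{The seed wave}
Let $v$ be a phase on $S$ along which $X$ is bent. Let $L_v$ and $\cT_v$ be its operators, and let $Z:S\to\R^{1+3}$ solve $\cT_vZ=0$. By compactness there is $c_0>0$ such that every ray meets $\{|\ip n{L_v^2X}|>c_0\}$ in each of the three windows
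\[
-8\ell<t-t_*<-7\ell,\qquad 7\ell<t-t_*<\tfrac{15}2\ell,\qquad \tfrac{15}2\ell<t-t_*<8\ell .
\]
Let $\Gamma$ be the part of this set which lies in the windows. Applying Lemma \ref{cutoff} in the first two windows, we find $\chi$ which equals $1$ for $|t-t_*|\leqslant7\ell$ and vanishes before the first window and after the second, and such that $L_v\chi$ has compact support in $\Gamma$.

Take $A^0=a\chi Z\sin\theta$ with $a>0$ small. Then $\cT_vA^0=2a(L_v\chi)Z\sin\theta$ and $\kappa=\ip n{L_v^2X}+O(a)$. So Lemma \ref{block} applies, with $t_1=t_*+\frac{15}2\ell$. Moreover $b,b'=O(a)$, and $b=0$ for $|t-t_*|\leqslant7\ell$. We call the frequency $\mu$. The resulting pair $(X^\mu,G^\mu)$ satisfies
\begin{gather}
\|X^\mu-X\|_{C^1}\leqslant C'a+O(\mu^{-1}),\label{seed small}\\
\pa^2X^\mu=-a\mu\sin(\mu v)\,Z\,dv\otimes dv+O(1)\qquad\text{for }|t-t_*|\leqslant7\ell ,\label{seed curvature}
\end{gather}
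where $C'$ is independent of $a$ and $\mu$.

\subsubsection*{The Kuiper profile}
Let $u$ be a second phase on $S$, and let $R$ be a small smooth function supported in $|t-t_*|<6\ell$. Put $\xi=du$, $V=g^{-1}\xi$ and $q=g^{-1}(\xi,\xi)$. Define
\begin{equation}\label{Kuiper}
K'=R\gamma\cos\theta\;n+b_0\,dX(V),\qquad b_0=\frac{w}{1+\sqrt{1+qw}},\qquad w=R^2(1-\gamma^2\cos^2\theta).
\end{equation}
Here $\gamma=\gamma(qR^2)$ is the smooth function with $\gamma(0)=\sqrt2$ for which $b_0$ has mean zero in $\theta$. It exists for small $|qR^2|$, by the implicit function theorem applied to the mean of $b_0/R^2$. Let $K$ be the primitive of $K'$ with mean zero.

Since $2b_0+qb_0^2=w$, the map $P_K=dX+K'\otimes\xi$ satisfies
\begin{equation}\label{Kuiper metric}
\ip{P_K}{P_K}=g+(2b_0+qb_0^2+R^2\gamma^2\cos^2\theta)\,\xi\otimes\xi=g+R^2\,\xi\otimes\xi .
\end{equation}
Let $N_K$ be the unit normal of its range. The frame formed by $P_K$ and $N_K$ equals $\cF(\Id+O(|R|))$, with a constant which depends only on bounds for $g$, $g^{-1}$ and $\xi$.

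\subsubsection*{The main wave}
\begin{lm}\label{main wave}
In the situation above, suppose that $u$ and $v$ are transversal and that $\ip{N_K}Z\neq0$ on $S\times\T$. Then for every $\nu>0$ there are a harmonic pair $(X^+,G^+)$ on $I$, equal to $(X,G)$ before $S$, and a function $\vartheta:S\to\T$ such that
\begin{equation}\label{main est}
\|X^+-X\|+\|G^+-G\|+\|dX^+-P_K(x,\vartheta(x))\|\leqslant\nu .
\end{equation}
Here $P_K=dX$ outside $S$.

Suppose also that finitely many further phases are given, each transversal to $u$ and $v$, and each defined on a slab which contains a time with $|t-t_*|>8\ell$. Then they can be replaced by phases for $G^+$ which are $\nu$-close to them in $C^1$.
\end{lm}
\begin{proof}
We choose $a$ small, then $\mu$ large, and then $\lambda$ large.

Add the seed wave. By Lemma \ref{persistence} there is a phase $u^\mu$ for $G^\mu$ which tends to $u$ in $C^1$ and is bounded in $C^2$. From now on $L$ and $\cT$ belong to $(\tau^\mu,u^\mu)$. The field $L$ is bounded in $C^1$, and $|Lv|$ is bounded from below, uniformly for large $\mu$. In particular $\cT K$ and $\cT K'$ are $O(1)$.

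For $j\in\Z$ let $K_j$ solve $\cT K_j=0$ with $K_j=K$ on $\{\mu v=j\pi\}$. In the region $|\mu v-j\pi|\leqslant\pi$ we have $K_j-K=O(\mu^{-1})$, and the same holds for the $\theta$-derivative. Choose $\zeta\in C_c^\infty(-\frac{3\pi}4,\frac{3\pi}4)$ with $\zeta=1$ on $[-\frac\pi4,\frac\pi4]$ and $\sum_j\zeta(\cdot-j\pi)=1$. Put
\[
\zeta_j=\zeta(\mu v-j\pi),\qquad A^0=\sum_j\zeta_jK_j .
\]
This is a profile, supported within $O(\mu^{-1})$ of the support of $K$. Together with their $\theta$-derivatives,
\begin{equation}\label{staircase}
A^0-K=O(\mu^{-1}),\qquad \cT A^0=2\sum_j(L\zeta_j)(K_j-K)=O(1).
\end{equation}
Moreover $\cT A^0$ vanishes unless $|\sin\mu v|\geqslant2^{-1/2}$.

We check the hypotheses of Lemma \ref{block} for $(X^\mu,G^\mu)$, $u^\mu$ and $A^0$, with
\[
\Gamma=\{|t-t_*|<7\ell,\ |\sin\mu v|>\tfrac12\}.
\]
By \eqref{seed small} and \eqref{staircase}, the range $\Pi$ is close to that of $P_K$. So it is timelike, and $|\ip NZ|$ is bounded from below. By \eqref{seed curvature},
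\[
\kappa=-a\mu\sin(\mu v)(Lv)^2\ip NZ+O(1)\qquad\text{for }|t-t_*|\leqslant7\ell .
\]
Hence $|\kappa|\gtrsim\mu$ on $\Gamma\times\T$, with a constant depending on $a$, and (i) holds. Condition (ii) holds with $t_1=t_*+\frac{13}2\ell$, since $|Lv|$ is bounded from below.

Since $\kappa'=O(\mu)$, \eqref{companion} and \eqref{staircase} give $b,b'=O(\mu^{-1})$. Thus $A'=K'+O(\mu^{-1})$. Now \eqref{block est} and \eqref{seed small} give \eqref{main est} with $\vartheta=\lambda u^\mu$.

Both changes of $\tau$ are supported in $|t-t_*|<8\ell$. So the last assertion follows from two applications of Lemma \ref{persistence}.
\end{proof}

\section{Estimates on the new metric error}\label{metric error}
\begin{proof}[Proof of Proposition \ref{inductive}]
\emph{Step 1: decomposition of $E$.} Apply Lemma \ref{geometric} twice, to get two disjoint sets of directions which we call even and odd. List them together as $k_1,\dots,k_M$. Choose $M$ further integer vectors $\tilde k_j$ so that all $2M$ directions are distinct. These choices depend only on $\cK$ and $c$.

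Let $\ell>0$ be small. Put $t_i=10i\ell$ and $S_i=\{|t-t_i|\leqslant9\ell\}$, and choose smooth $\chi_i(t)$ supported in $|t-t_i|<6\ell$ with $\sum\chi_i^2=1$. We keep only the indices $i$ for which $S_i$ meets $I^+\times\T^2$. Slabs of the same parity are disjoint.

On each $S_i$ which has the parity of $k_j$, solve the eikonal equation with the data $k_j\cdot y$ and $\tilde k_j\cdot y$ at $t=t_i$. For small $\ell$ this gives phases $u_j$ and $v_j$ with
\[
du_j=\xi(G,k_j)+O(\ell),\qquad dv_j=\xi(G,\tilde k_j)+O(\ell).
\]
All these phases are pairwise transversal. On the same slabs put $R_j=\delta^{1/2}\chi_i\,\rho_j(G,E/\delta)$. Then
\begin{equation}\label{decomposition}
E=\sum_{j=1}^MR_j^2\,du_j\otimes du_j+O(\ell)\quad\text{on }I^+\times\T^2,\qquad |R_j|\lesssim\delta^{1/2}.
\end{equation}

\emph{Step 2: adding the waves.} We treat $j=1,\dots,M$ in turn, working on all slabs of the relevant parity at once. First use Lemma \ref{generic} to make the current immersion bent along $v_j$. This leaves $G$ unchanged. Then apply Lemma \ref{main wave} with $u_j$, $v_j$ and $R_j$, and with a tolerance $\nu'$ to be chosen. For $Z$ we take the solution of $\cT_{v_j}Z=0$ which equals the normal $n$ of the \emph{original} immersion at $t=t_i$.

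The phases not yet used are carried along by the last assertion of Lemma \ref{main wave}. Its hypothesis holds because each slab contains a time whose distance from all centers of a given parity exceeds $8\ell$. For the slab's own parity take $t_i-\frac{17}2\ell$, and for the other parity take $t_i$. Transversality is preserved if $\nu'$ is small.

By \eqref{Kuiper metric}, step $j$ adds $R_j^2du_j\otimes du_j$ to the induced metric and multiplies the frame on the right by $\Id+O(\delta^{1/2})$, up to errors which tend to zero with $\nu'$. If $\delta_*$ is small, the induced metrics stay in a fixed compact set of Lorentzian forms, and the profiles \eqref{Kuiper} are defined. All frames that occur then equal $\cF(\Id+O(\delta^{1/2}))$, where $\cF$ is the original frame and the constant depends only on $\cK$ and $c$.

It remains to check that $\ip{N_K}Z\ne0$. The vector $Z(x)$ is a positive multiple of $n(\bar x)$, where $\bar x$ is the point at time $t_i$ on the ray through $x$. Since $|\bar x-x|=O(\ell)$,
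\[
\ip{N_K(x,\theta)}{n(\bar x)}=1+O(\delta^{1/2})+O(\ell)>0
\]
if $\delta_*$ is small in terms of $\cK$ and $c$, and $\ell$ is small in terms of the original pair.

Choosing first $\ell$ and then $\nu'$ small, we obtain \eqref{inductive est} from \eqref{decomposition}.

\emph{Step 3: families.} We use the same $\ell$, the same seed amplitudes and the same frequencies for all members. When Lemma \ref{generic} is applied to one member, we add to every member the solution of its own equation \eqref{wave} with the Cauchy data that $\psi$ has at the left end of $I$. These solutions are small in $C^\infty$, and they preserve the agreement. Being bent is an open condition, so it can be arranged for all members and slabs in turn.

All other operations are causal. Phases, cutoffs and profiles on a slab are built from the pair on that slab, apart from the function $Y$ in Lemma \ref{block}. Both $Y$ and $\psi$ in that lemma solve wave equations forward in time. So we can make identical choices on all slabs which lie in the region of agreement. Each of the $2M$ applications of Lemma \ref{block} then moves the time of agreement back by at most $18\ell$. We take $36M\ell\leqslant\nu$.
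\end{proof}

\begin{proof}[Proof of Proposition \ref{bifurcating}]
Choose a short slab in $J\times\T^2$ and, for each member, a phase $v$ on it. Use Lemma \ref{generic} as in Step 3 above to obtain $X^\flat$ bent along $v$. Let $Z$ solve $\cT_vZ=0$ and equal the normal at the center of the slab, so that $\ip nZ>0$ on the slab. Let $(X^\sharp,G^\sharp)$ be the result of adding the seed wave to $(X^\flat,G)$. The assertions follow from \eqref{seed small} and \eqref{seed curvature}, for small $a$ and large $\mu$.
\end{proof}

\section{Correction of the trace error}\label{trace error}
\begin{proof}[Proof of Proposition \ref{trace}]
Let $\sigma$ be a symmetric tensor with $\sigma^{1\beta}=0$. The cofactor matrix of $\tau$ is $-G$. So, for fixed $g$, the trace error \eqref{errors} of $\tau+\sigma$ is exactly
\begin{equation}\label{m sigma}
m-H_{\alpha\beta}\sigma^{\alpha\beta}+3\tau^{11}\big(\sigma^{00}\sigma^{22}-(\sigma^{02})^2\big),\qquad H=3G-g .
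\end{equation}
Since $\pa_0$ is timelike for $G$, we have $\tau^{11}>0$. Since $H_{00}<0<H_{22}$, there are two smooth $H$-null vector fields $l_\pm=\pa_0+c_\pm\pa_2$ with $c_+>c_-$, and $H(l_+,l_-)\neq0$. Put $\Lambda=3\tau^{11}(c_+-c_-)^2$. For
\[
\sigma=p_+\,l_+\otimes l_++p_-\,l_-\otimes l_-+p_0\,(l_+\otimes l_-+l_-\otimes l_+),
\]
the expression \eqref{m sigma} equals $m-2p_0H(l_+,l_-)+\Lambda(p_+p_--p_0^2)$.

Let $\chi(t)\in[0,1]$ equal $1$ on $I^+$ and vanish near the left end of $I$. Choose
\[
p_+=e\chi\cos\theta,\qquad p_-=-\frac{2m\chi}{e\Lambda}\cos\theta,\qquad p_0=-\frac{m\chi^2\cos2\theta}{2H(l_+,l_-)} .
\]
Then $\sigma$ is a profile with mean zero in $\theta$, and $|\sigma|\lesssim e$. On $I^+$, \eqref{m sigma} reduces to $-\Lambda p_0^2=O(e^4)$. Put $\tau^\lambda=\tau+\sigma(x,\lambda x^1)$. If $e_*$ is small, this is a Lorentzian form for which $dt$ and $\pa_0$ are uniformly timelike.

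It remains to restore \eqref{wave}. Since $\sigma^{1\beta}=0$, no factor $\lambda$ appears in
\[
\pa_\alpha(\tau^{\lambda,\alpha\beta}\pa_\beta X)=f(x,\lambda x^1),\qquad f=\pa_\alpha(\sigma^{\alpha\beta}\pa_\beta X).
\]
The profile $f$ has mean zero. Let $B$ be the profile with mean zero that solves $\tau^{11}B''=-f$. Then $\tilde X=X+\lambda^{-2}B(x,\lambda x^1)$ solves \eqref{wave} for $\tau^\lambda$ up to an error which is $O(\lambda^{-1})$, together with all its derivatives in $x^0$ and $x^2$. We remove this error by solving forward in time. By Lemma \ref{energy}(b), the exact solution $X^\lambda$ satisfies $\|X^\lambda-X\|_{C^1}=O(\lambda^{-1})$. So its trace error on $I^+$ is $O(e^4)+O(\lambda^{-1})$, and we take $\lambda$ large.

For a family we use the same $e$, $\chi$ and $\lambda$ for all members.
\end{proof}

\section{Proof of the main theorems}\label{main proof}
\subsection{Proof of Theorem \ref{thm 2}(a)}
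Call the strict subsolution $(X_0,G_0)$, with induced metric $g_0$ and metric error $D_0$.

We first choose coordinates. In a suitable $G_0$-orthonormal frame, $D_0=\operatorname{diag}(d_1+d_2,d_1,d_2)$ with $d_a>0$. Since $g_0=G_0-D_0$ is Lorentzian, $d_1,d_2<1$. Hence $H_0=2G_0+D_0$ is Lorentzian, and its timelike vectors are timelike for $G_0$. By a partition of unity there is a smooth $H_0$-timelike vector field with $t$-component $1$. After a time-dependent diffeomorphism of $\T^2$, we may assume that it is $\pa_0$. Then the pairs $(G_0-sD_0,G_0)$, $0\leqslant s\leqslant1$, are admissible at every point. Let $\cK$ be a compact admissible neighborhood of all of them.

Choose $c>0$ with $D_0\geqslant4cd\Id$, where $d$ is the largest eigenvalue of $D_0$ over all points. Choose $h\in(0,\frac12]$ with $2hd\leqslant\delta_*$. For small $\varepsilon>0$ put
\[
s_q=(1-h)^q,\qquad\delta_q=2hds_q,\qquad e_q=\varepsilon2^{-q}s_q .
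\]
Take compact intervals $I_q\supset I'$ with $I_0=I$, each lying in the interior of the previous one. We construct harmonic pairs $(X_q,G_q)$ on $I_q$ with $\|m_q\|<e_q^2$ and
\begin{gather}
\|G_{q+1}-G_q\|+\|s_{q+1}^{-1}D_{q+1}-s_q^{-1}D_q\|\leqslant C_1\varepsilon2^{-q},\label{it 1}\\
\|\cF_q^{-1}\cF_{q+1}-\Id\|\leqslant C_1\delta_q^{1/2},\qquad\|X_{q+1}-X_q\|\leqslant\nu_q .\label{it 2}
\end{gather}
Here $C_1$ depends only on $\cK$ and $c$. The number $\nu_q\in(0,\varepsilon2^{-q-1}]$ may be chosen as small as we wish once $(X_q,G_q)$ is known.

We have $m_0=0$. Suppose that the pairs up to index $q$ have been constructed. By \eqref{it 1}, $G_q$ and $s_q^{-1}D_q$ are within $2C_1\varepsilon$ of $G_0$ and $D_0$. So $(g_q,G_q)$ lies well inside $\cK$ if $\varepsilon$ is small.

Apply Proposition \ref{trace} with $e=e_q$ and a small tolerance $\nu$. We obtain a pair $(\hat X,\hat G)$ on an intermediate interval, with $\hat D=D_q+O(e_q)$ and $\hat m=O(e_q^4)$. The tensor
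\[
E=h\big(\hat D-\tfrac13(\tr_{\hat G}\hat D)\hat G\big)=hs_q\big(D_0+O(\varepsilon)\big)
\]
is traceless and satisfies $c\delta_q\Id\leqslant E\leqslant\delta_q\Id$. Apply Proposition \ref{inductive} to $(\hat X,\hat G)$ and $E$, and call the result $(X_{q+1},G_{q+1})$. Then
\[
D_{q+1}=\hat D-E+O(\nu)=(1-h)D_q+O(e_q),\qquad m_{q+1}=\hat m+O(\nu)=O(e_q^4),
\]
where we used $\tr_{\hat G}E=0$ and took $\nu$ small. Since $e_{q+1}\geqslant e_q/4$, we have $\|m_{q+1}\|<e_{q+1}^2$ for small $\varepsilon$. The bounds \eqref{it 1} and \eqref{it 2} follow as well.

Since $\sum\delta_q^{1/2}<\infty$, the frames converge uniformly, with a bound independent of $\varepsilon$. So $X_q\to X$ in $C^1$ on $I'$, and $\|X-X_0\|\leqslant\varepsilon$. Also $G_q\to G$ uniformly, with $\|G-G_0\|\leqslant2C_1\varepsilon$, and $D_q\to0$. Hence $g_X=G$. Passing to the limit in \eqref{wave} gives \eqref{stationary}. Letting $\varepsilon\to0$ produces the sequence in \eqref{convergence}.\qed

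\subsection{Proof of Theorem \ref{thm 2}(b)}
Let $g_k=g_{X_k}$ and $\tau_k=\sqrt{|g_k|}\,g_k^{-1}$, and let $n_k$ be the normal of $X_k$. Then $\tau_k\to\tau$ uniformly and $dX_k\rightharpoonup dX$ weakly-$*$. So $X$ solves \eqref{wave}. Let $\eta_4$ denote the metric of $\R^{1+3}$. By \eqref{stationary},
\[
\sqrt{|g_k|}\,(\eta_4^{-1}-n_k\otimes n_k)=\tau_k^{\alpha\beta}\,\pa_\alpha X_k\otimes\pa_\beta X_k=\pa_\beta\big(\tau_k^{\alpha\beta}\,\pa_\alpha X_k\otimes X_k\big).
\]
The right side converges in distributions to $\tau^{\alpha\beta}\pa_\alpha X\otimes\pa_\beta X$. Taking the trace gives $\tr_Gg_X=3$. Since $n_k\otimes n_k\geqslant0$, we also get
\[
G^{\alpha\beta}\pa_\alpha X\otimes\pa_\beta X\leqslant\eta_4^{-1}.
\]
Evaluate this on the covector $\ip{dX(g_X^{-1}\omega)}{\cdot}$, where $\omega$ is any covector on $I\times\T^2$. The result is $G^{-1}(\omega,\omega)\leqslant g_X^{-1}(\omega,\omega)$. By \eqref{monotone}, $G\geqslant g_X$.\qed

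\subsection{Proof of Theorem \ref{thm 1}}
Run the iteration from \eqref{plane}, with $I=[-T-2,T+2]$ and $I'=[-T-1,T+1]$. For small $\delta$ we may use a fixed neighborhood $\cK$ of $(\eta,\eta)$, a fixed $c$, and $h=\frac12$. Then $\sum\delta_q^{1/2}\lesssim\delta^{1/2}$. We take the parameter $\varepsilon$ of the iteration much smaller than $\delta$ and $T$.

By \eqref{it 2}, every $X_q$ and the limit $X$ are within $O(\delta^{1/2})$ of $X_0$ in $C^1$ and within $\varepsilon$ in $C^0$. They differ from $X_0$ by periodic functions. So their images contain graphs of periodic functions $\varphi_q$ and $\varphi$ over $[-T,T]\times\R^2$, with $C^1$ norm $O(\delta^{1/2})$. The function $\varphi$ is a conservative weak solution.

Now double the family at the end of every stage, by Proposition \ref{bifurcating} with $J=(T/2,3T/4)$. If the tolerance is small, this preserves the bound on $m_q$, and it preserves \eqref{it 1} and \eqref{it 2} with a larger constant $C_1$. The second derivatives of a graph function are comparable to the second fundamental form of its graph. So the two descendants of a pair have different graphs over $[-T,T]\times\T^2$ when the tolerance is small. Graphs which were already different remain so.

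At stage $q$ we thus have $2^q$ distinct graph functions. Let $\Delta_q>0$ be the least uniform distance between two of them. Choose the later numbers $\nu_p$, $p\geqslant q$, so small that the graph functions move by less than $\Delta_q/3$ in total. Then distinct branches of the binary tree have distinct limits.

Finally, choose the tolerances in Proposition \ref{inductive} with sum less than $T/4$. Then all pairs agree up to time $T/4$. Since $\varepsilon<T/4$, the limit graphs coincide for $t\leqslant0$. Taking $\delta$ small makes their $C^1$ norms as small as required.\qed

\subsection{Proof of Corollary \ref{cor BI}}
Let $\varphi$ be one of the solutions of Theorem \ref{thm 1}, and let $\tau=\sqrt{|g|}\,g^{-1}$. Put $\varrho=\sqrt{|g|}$ and
\[
\mathbf D=(0,0,-\pa_t\varphi/\varrho),\qquad\mathbf B=(\pa_2\varphi,-\pa_1\varphi,0).
\]
These fields do not depend on $x^3$. Since $\mathbf D\cdot\mathbf B=0$, we find
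\[
\mathsf h=(1+|\nabla_y\varphi|^2)/\varrho=-\tau^{00},\qquad\pa_{\mathbf D}\mathsf h=\varrho\mathbf D,\qquad\pa_{\mathbf B}\mathsf h=\mathbf B/\varrho,\qquad\mathbf P=-(\tau^{01},\tau^{02},0).
\]
So \eqref{BI} reduces to the equation in \eqref{system}. The momentum flux in \eqref{ABI} is block diagonal, and its upper $2\times2$ block is $-(\tau^{ij})$. So \eqref{ABI} reduces to \eqref{conservation}. Different functions $\varphi$ give different fields, because the fields determine $d\varphi$ and the functions agree for $t\leqslant0$.\qed

\appendix
\section{Estimates for the wave equation}
\begin{lm}\label{energy}
Let $\tau^\lambda$ be smooth, with values in a fixed compact set of Lorentzian forms with $\tau^{00}<0$. Let $\psi$ solve $\pa_\alpha(\tau^{\lambda,\alpha\beta}\pa_\beta\psi)=f^\lambda$ on $I\times\T^2$, where $\psi$ and $f^\lambda$ vanish near the left end of $I$.
\begin{itemize}
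\item[(a)] Suppose that $|\pa^k\tau^\lambda|\lesssim\lambda^{k-1}$ for $1\leqslant k\leqslant4$ and $|\pa^kf^\lambda|\lesssim\lambda^{k-2}$ for $0\leqslant k\leqslant3$. Then $\|\psi\|_{C^1}\lesssim\lambda^{-1}$ and $\|\psi\|_{C^2}\lesssim1$.
\item[(b)] Suppose that $\pa_0$ is uniformly timelike and that the entries $\tau^{\lambda,1\beta}$ do not depend on $\lambda$. Suppose also that $\pa_*^k\tau^\lambda=O(1)$ and $\pa_*^kf^\lambda=O(\lambda^{-1})$ for all $k\geqslant0$, where $\pa_*$ stands for $\pa_0$ or $\pa_2$. Then $\|\psi\|_{C^1}\lesssim\lambda^{-1}$.
\end{itemize}
\end{lm}
\begin{proof}
(a) The coefficients are uniformly Lipschitz, so the basic energy estimate holds with a constant independent of $\lambda$. Divide the equation by $\tau^{\lambda,00}$ and apply $\lambda^{-k}\nabla_y^k$, $k\leqslant3$. The commutators are bounded in $L^2(\T^2)$ by a constant times
\[
\mathcal E(t)=\sum_{k\leqslant3}\lambda^{-k}\|\pa\psi(t)\|_{H^k(\T^2)} .
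\]
Gronwall's inequality gives $\mathcal E\lesssim\lambda^{-2}$. Apply $\|F\|_{L^\infty(\T^2)}\lesssim\lambda\|F\|_{L^2}+\lambda^{-1}\|F\|_{H^2}$ to $F=\pa\psi$ and to $F=\nabla_y\pa\psi$. The equation then bounds $\pa_t^2\psi$, and integration in time bounds $\psi$.

(b) The energy $\int(-\tau^{\lambda,00}|\pa_t\psi|^2+\tau^{\lambda,ij}\pa_i\psi\cdot\pa_j\psi)\,dy$ is coercive, because $dt$ and $\pa_0$ are timelike. Its time derivative involves no derivative of $\tau^\lambda$ other than $\pa_t\tau^\lambda$. So the basic energy estimate is again uniform.

After division by $\tau^{11}$, the equation expresses $\pa_1^2\psi$ as $f^\lambda/\tau^{11}$ plus a linear combination of $\pa\pa_*\psi$ and $\pa\psi$. The coefficients are bounded together with all their $\pa_*$-derivatives. Commuting this form of the equation with $\pa_*^k$, we find by Gronwall's inequality that $\|\pa\pa_*^k\psi(t)\|_{L^2}\lesssim\lambda^{-1}$ for every $k$. The equation gives the same bound for $\pa_1^2\pa_*^k\psi$. We conclude by applying $\|F\|_{L^\infty(\T^2)}\lesssim\sum_{i,j\leqslant1}\|\pa_1^i\pa_2^jF\|_{L^2}$ to $F=\pa\psi$.
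\end{proof}

\section{Two technical lemmas}\label{technical}
\begin{proof}[Proof of Lemma \ref{generic}]
Fix a point $p$ of the slab and a null covector $\omega$ at $p$ with $\omega(L)\ne0$. For $2\leqslant k\leqslant5$, the polynomial $\pi_k=(\omega\cdot(x-p))^k$ solves \eqref{wave} up to $O(|x-p|^{k-1})$. Let $\psi_k$ be a periodic scalar solution whose Cauchy data at the time of $p$ agree with those of $\pi_k$ near $p$. Then $\psi_k=\pi_k+O(|x-p|^{k+1})$.

Perturb $X$ in the direction $\psi_k\,n(p)$. The first variation of $L^jf(p)$ is zero for $j<k-2$, and it equals $k!\,\omega(L)^k\neq0$ for $j=k-2$. Let
\[
\Phi(x,\psi)=(f,Lf,L^2f,L^3f)(x)\in\R^4,
\]
computed for $X+\psi$. We have shown that $\pa_\psi\Phi(p,0)$ is onto. By compactness there is a finite-dimensional space $\mathcal V$ of solutions such that $\pa_\psi\Phi(x,\psi)|_{\mathcal V}$ is onto for all $x$ in the slab and all small $\psi\in\mathcal V$. The zero set of $\Phi$ is then contained in a manifold of dimension $\dim\mathcal V+3-4$. Its projection to $\mathcal V$ has measure zero, and any small $\psi$ outside this projection will do.
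\end{proof}

\begin{proof}[Proof of Lemma \ref{persistence}]
Let $t^*$ be a time in $S'$ near which $\tau^\lambda=\tau$. For $y_0\in\R^2$, follow the null bicharacteristic of $\tau^\lambda$ which starts from the covector $dv(t^*,y_0)$. Let $y^\lambda(t,y_0)$ be its position and $p^\lambda(t,y_0)$ its momentum at time $t$. We claim that, on $S'$, the map $y^\lambda$ converges in $C^1$ to the corresponding map for $\tau$, and that $p^\lambda$ converges uniformly and is bounded in $C^1$. We also claim that $p^\lambda$ converges in $C^1$ during any time interval on which $\tau^\lambda=\tau$.

On such an interval the flow does not depend on $\lambda$, so these properties propagate. Consider next a slab on which $u$ is defined. The bicharacteristics start in it, or enter it, at a time near which $\tau^\lambda=\tau$. Use the coordinates $(u,z)$ with $z=(t,k^\perp\cdot y)$, where $k$ is the integer vector of $u$. They are global on the lift of the slab to $y\in\R^2$, because $k\cdot\nabla_yu>0$.

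Near the limiting bicharacteristics we have $\pa_{p_u}\tau^\lambda(p,p)=2\tau^\lambda(du,p)\neq0$, by transversality. So the null cone is a graph $p_u=h^\lambda(u,z,p_z)$ there. The fast dependence in \eqref{tau lambda} is through $\lambda u$ alone. Hence $h^\lambda$ converges uniformly together with all its derivatives in $(z,p_z)$, and $\pa_uh^\lambda$ is bounded. With $u$ as the parameter, the bicharacteristics solve
\[
\frac{dz}{du}=-\pa_{p_z}h^\lambda,\qquad\frac{dp_z}{du}=\pa_zh^\lambda .
\]
The right sides converge uniformly together with their derivatives in $(z,p_z)$. So $(z,p_z)$ converges in $C^1$ as a function of $(u,y_0)$. The remaining component $p_u=h^\lambda$ converges uniformly and is bounded in $C^1$, and it converges in $C^1$ where $\tau^\lambda=\tau$. Since $dt/du$ stays away from zero, we may return to the parameter $t$. This proves the claims.

For $\tau$, the map $y_0\mapsto y(t,y_0)$ is a diffeomorphism, because $v$ is a smooth phase. So the same is true for $\tau^\lambda$ when $\lambda$ is large. By the method of characteristics, $v^\lambda(t,y^\lambda(t,y_0))=v(t^*,y_0)$ defines a smooth solution of the eikonal equation with $dv^\lambda=p^\lambda$. It has the periods of $v$, and the claims give the stated convergence and bounds.
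\end{proof}

\end{document}
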